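# Better transmission in any order: lossy compression over combinations of quantum channels

Claude

*Autonomous unpublished manuscript*

**Abstract.** With block coding, the distortion at which a classical source can be sent over a channel is fixed by the classical capacity. Capacities of classical channels add, so the channel with more capacity is the better choice in every combination. For quantum channels the capacity was recently found to be strictly superadditive. We show that superadditivity is the only rule. Every continuous, nonnegative, concave and homogeneous function of the numbers of uses of $m$ channels is, to any accuracy, the classical capacity of some $m$ quantum channels. In the three-box guessing game, replacing one of two channels by a channel of lower capacity can therefore raise the payout from nearly $1/3$ to $1$, with entangled encoding and decoding allowed throughout. We also realize any monotone access structure with channels on $O(t)$ qubits: authorized sets have capacity linear in $t$, and all other sets have exponentially small capacity.

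***Introduction.—*** A source that produces more information than a channel can carry must be sent with some distortion. For classical channels, the least distortion depends only on the capacity, and the capacities of channels used together add. One number therefore ranks all channels, whatever other channels are available.

Agrawal, Tarafder, Smith, Roy and Banik [1] examined this ranking for quantum channels. In the guessing game of Ref. [2] with three boxes, they found a depolarizing channel that pays more than a qubit channel of larger capacity. The advantage is below $0.015$ dollars and concerns a single channel use. They asked whether it survives entangled encoding and decoding, and suggested that no single capacity describes the utility of a channel. The single-use payout has since been studied as the communication value [3].

For a channel used alone, block coding removes the effect, by source–channel separation [4]. What remains is the behaviour of the capacity when channels are combined. Hastings showed that the Holevo information is not additive [5], and the gap can be unbounded [6]. Collins and Youn obtained a regularized violation in an infinite-dimensional commuting-operator setting [7]. The closest result to ours is that of Wang [8], as reported in Ref. [9]: there are two channels whose classical capacities are extensively superadditive. We claim no priority for non-additivity of a pair, although our proofs do not use that result.

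Here we determine, up to arbitrarily small error, all the ways in which the capacities of any number of channels can combine. To our knowledge, neither this characterization nor a capacity gain that requires three or more different channels was known. As a consequence, the reversal of Ref. [1] reappears at the largest possible size under unrestricted coding, once a second channel is present.

***Preliminaries.—*** All channels are finite dimensional, and logarithms have base 2. We write $\mathcal N^*$ for the dual of a channel, $\tau$ for the maximally mixed state, and $\tau(Y)$ for the normalized trace. For a vector $\mathbf n$ of nonnegative integers, let $\mathcal N^{\mathbf n}=\bigotimes_i\mathcal N_i^{\otimes n_i}$ and $|\mathbf n|=\sum_in_i$. The classical capacity is $C(\mathcal N)=\lim_t\chi(\mathcal N^{\otimes t})/t$, where $\chi$ is the Holevo information [10].

Define the *deficit* of $B$ given $R$ by the relative entropy $\Delta(B|R)=D(\omega_{BR}\|\tau\otimes\omega_R)$. It lies in $[0,2\log d_B]$ and does not increase when $R$ is processed. The total deficit $\Delta(\omega)=D(\omega\|\tau)$ obeys the chain rule $\Delta(\omega)=\sum_s\Delta(B_s|B_1\dots B_{s-1})$. Put

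$$f(\mathcal N)=\sup_t\frac1t\max_\rho\Delta\big(\mathcal N^{\otimes t}(\rho)\big).$$

The supremum is a limit, and $C\le f$. Both $C$ and $f$ are superadditive under tensor products and linear under tensor powers.

We use two substantial results from the literature.

*Exponential strong converse* ([11]; also Theorem 3.3 of [9]). For every channel $\mathcal N$ and $r>C(\mathcal N)$ there is $c>0$ such that, for large $t$, every code for $\mathcal N^{\otimes t}$ with at least $2^{tr}$ messages has average success probability at most $e^{-ct}$.

*Strong convergence* [12]. Take independent $D\times D$ matrices with independent centered complex Gaussian entries of variance $1/D$. As $D\to\infty$, the norm of any fixed polynomial in these matrices and their adjoints, with matrix coefficients, converges almost surely. The limit is obtained by replacing the $j$th matrix by $e_j+e_j'^\dagger$. Here $e_j,e_j'$ are creation operators on the full Fock space, so they are isometries with mutually orthogonal ranges.

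A state on $AR$ is *$K$-extendible* if it is a marginal of a state on $AR_1\dots R_K$ that is invariant under permutations of the $R_j$. We need three kinds of channel.

I. Diluted channel ($\mathcal N_{[K]}$): The channel outputs a uniformly random label in $\{1,\dots,K\}$, together with $\mathcal N(\rho)$ if the label is 1 and $\tau$ otherwise. This divides $\Delta(B|R)$ by $K$. If $R$ consists of outputs of diluted channels, each with at least $K$ labels, then its joint state with any other system is $K$-extendible. To see this, hand distinct random labels to $K$ receivers, independently for each use.

II. Two-block channel ($\Phi$): Take operators $\alpha_i:\mathcal H\to\mathcal G$ and $\beta_i:\mathcal H'\to\mathcal G'$, for $1\le i\le k$, with $\sum_i\alpha_i^\dagger\alpha_i\le5I$ and $\sum_i\beta_i^\dagger\beta_i\le5I$. The input space is $(\mathcal H\otimes\mathcal G')\oplus(\mathcal G\otimes\mathcal H')$. The output has basis $|1i\rangle,|2i\rangle$, and $\Pi_1,\Pi_2$ project onto its two blocks.

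Let $E_{1i}=\alpha_i\otimes I$ act on the first summand and $E_{2i}=I\otimes\beta_i$ on the second, each vanishing on the other. With $\Psi(Y)=\sum_{\mu\nu}Y_{\mu\nu}E_\mu^\dagger E_\nu$, define

$$\Phi^*(Y)=\tau(Y)I+\frac1{20}\Psi\Big(Y-\sum_b\frac{\operatorname{Tr}\Pi_bY}{k}\,\Pi_b\Big).$$

The unital map

$$2\Phi^*(Y)-\tau(Y)I=\frac{\Psi(Y)}{10}+\sum_b\frac{\operatorname{Tr}\Pi_bY}{k}\Big(\frac I2-\frac{\Psi(\Pi_b)}{10}\Big)\tag{1}$$

is completely positive. Hence $\Phi$ is a channel.

III. Scrambled channel ($\mathcal N^{(t,p)}$): Let $p\ge0$, and let the output of $\mathcal N$ consist of qubits. The channel applies $\mathcal N^{\otimes t}$ and then a Pauli operator chosen by the sender through a classical input. It next draws a list of $M=\lceil2^{tp}\rceil$ uniform, pairwise independent Pauli operators and applies one of them at random. It outputs the resulting state and the uniform seed that generated the list. Affine functions over a binary finite field give a seed of $O(t)$ bits.

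***Payout with block coding.—*** A referee hides a dollar in one of $N$ boxes, uniformly at random. Alice sees the box $x$ and uses a channel once, and Bob opens a box $\hat x$. We let them encode and decode $t$ independent rounds jointly, with arbitrary states and measurements. Their best payout per round is

$$\Theta_N(\mathcal N)=\sup_t\ \max_{\text{codes}}\ \frac1t\sum_{s=1}^t\Pr[\hat x_s=x_s].$$

The term $t=1$ is the payout of Ref. [1], and $1-\Theta_N$ is the least Hamming distortion. Source–channel separation [4] gives

$$\Theta_N(\mathcal N)=\varphi_N\big(C(\mathcal N)\big).\tag{2}$$

Here $\varphi_N$ is the inverse of $\theta\mapsto\log N-h_2(\theta)-(1-\theta)\log(N-1)$ on $[1/N,1]$, with $h_2$ the binary entropy, and $\varphi_N=1$ beyond $\log N$. This function is continuous and nondecreasing. For two channels compared in isolation, the reversal therefore disappears under block coding.

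***When lower capacity wins.—*** Suppose now that each round offers $n_i$ uses of a channel $\mathcal N_i$, for $i=1,\dots,m$.

**Theorem 1.** *Let $F:\mathbb R_+^m\to\mathbb R_+$ be continuous, concave and homogeneous of degree one. For every $\varepsilon>0$ there are channels $\mathcal N_1,\dots,\mathcal N_m$ such that*

$$|C(\mathcal N^{\mathbf n})-F(\mathbf n)|\le\varepsilon|\mathbf n|\quad\text{for all }\mathbf n.$$

*Conversely, for any channels, $\mathbf n\mapsto C(\mathcal N^{\mathbf n})$ extends to a function of this kind.*

**Theorem 2.** *Let $\mathcal F$ be an upward-closed family of nonempty subsets of $\{1,\dots,m\}$. There is $c>0$ such that, for all large $t$, there are channels $\mathcal N_1,\dots,\mathcal N_m$ with $O(t)$ input and output qubits for which $C(\bigotimes_{i\in J}\mathcal N_i)$ is at least $ct$ if $J\in\mathcal F$ and at most $2^{-ct}$ otherwise.*

Table I shows the case $F=3\varepsilon n_2+2\min(n_1,n_2)$. The channel $\mathcal N_1$ has less capacity than $\mathcal N_2$. Yet exchanging one of two copies of $\mathcal N_2$ for $\mathcal N_1$ takes the players from almost blind guessing to the full dollar.

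| Channels in each round | Capacity | $\Theta_3$ |
|---|---|---|
| $\mathcal N_1$ | at most $\varepsilon$ | $1/3+O(\sqrt\varepsilon)$ |
| $\mathcal N_2$ | between $2\varepsilon$ and $4\varepsilon$ | $1/3+O(\sqrt\varepsilon)$ |
| $\mathcal N_2\otimes\mathcal N_2$ | at most $8\varepsilon$ | $1/3+O(\sqrt\varepsilon)$ |
| $\mathcal N_1\otimes\mathcal N_2$ | more than $2$ | $1$ |

TABLE I. Payouts in the three-box game under unrestricted coding.

More generally, take any table of payouts $\theta_{ij}=\varphi_N(c_{ij})\in[1/N,1]$, and let $F=\sum_{ij}c_{ij}\min(n_i,n_j')$. We obtain channels $\mathcal N_i$ and companions $\mathcal S_j$, all of nearly zero capacity, with $\Theta_N(\mathcal N_i\otimes\mathcal S_j)$ arbitrarily close to $\theta_{ij}$. In particular, the same $m$ channels can be ranked in each of the $m!$ possible orders by changing the companion.

The proof first shows that a widely shared memory is of little help to certain channels. This gives pairs of channels that help each other but gain little from pairs built at larger scales. We assemble these pairs into a gain that needs $L$ channels at once. Scrambling then removes all capacity except that gain.

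***Shared memories.—*** Let $X$ be a Hermiticity-preserving linear map with $X(I)=0$, and let $\{P_a\}$ be an orthonormal basis for the inner product $\tau(Y^\dagger Y')$. Put $x_a=X(P_a)$ and $\Gamma=\sum_{ab}|a\rangle\langle b|\otimes x_bx_a^\dagger$. We say that $X$ has *size* $(\kappa,\Lambda)$ if

$$\|X(Y)\|^2\le\kappa^2\tau(Y^\dagger Y)\ \text{ for all }Y,\qquad\|\Gamma\|\le\Lambda.$$

A change of basis conjugates $\Gamma$ by a unitary. In this section the $P_a$ are Hermitian and $P_0=I$. For a family of Hermitian operators $Y_a$, write $|Y|^2=\sum_aY_a^2$ and $x\cdot Y=\sum_ax_a\otimes Y_a$. The implied constants in Lemmas 1–3 are absolute.

**Lemma 1.** *Let $X$ have size $(\kappa,\Lambda)$, with the $x_a$ acting on $A$. Let $Y_a$ be Hermitian operators on $R$, and let $H=x\cdot Y$. In any $K$-extendible state with $K\ge6$,*

$$\langle H\rangle^2=O\Big(\big(\kappa^2+\Lambda/K\big)\langle|Y|^2\rangle+\langle H^2\rangle/K\Big).$$

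*Proof. Step 1.* This step uses the maximal-overlap argument of Ref. [13]. Let $U$ be a Hermitian family, and let $\operatorname{Var}(\phi)$ be the sum of its variances in a state $\phi$. We claim that the one-copy marginal of any permutation-invariant state of three copies has a decomposition $\sum_z\pi_z\phi_z$ with

$$\sum_z\pi_z\operatorname{Var}(\phi_z)\le\langle|U^{(1)}-U^{(2)}|^2\rangle.\tag{3}$$

Otherwise, convex separation gives a Hermitian $Q$, with $\operatorname{Tr}\phi Q\le\operatorname{Var}(\phi)$ for all mixed states $\phi$, such that

$$\Xi=\sum_jQ^{(j)}-\sum_{i<j}|U^{(i)}-U^{(j)}|^2$$

has positive expectation. After passing to a symmetric purification, $\Xi$ has a symmetric eigenvector $\psi$ with positive eigenvalue.

Choose a unit vector $v$ maximizing $|\langle vvv|\psi\rangle|$, and scale $\psi$ so that $\langle vvv|\psi\rangle=1$. For $w\perp v$ and complex $s$,

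$$|\langle(v+sw)^{\otimes3}|\psi\rangle|\le(1+|s|^2\|w\|^2)^{3/2}.$$

Expanding at $s=0$ gives $\langle wvv|\psi\rangle=0$ and $|\langle wwv|\psi\rangle|\le\|w\|^2/2$.

Shift each $U_a$ by a constant so that $w_a=U_av\perp v$. This leaves $\Xi$ unchanged, and $\nu=\sum_a\|w_a\|^2$ is the total variance in $v$. The eigenvalue is then

$$\langle vvv|\Xi|\psi\rangle=3\langle v|Q|v\rangle-6\nu+6\sum_a\langle w_aw_av|\psi\rangle\le3\nu-6\nu+3\nu=0,$$

a contradiction.

*Step 2.* We recall a property of the pretty good measurement [14]. Let $\varrho=\sum_z\pi_z\phi_z$, and attach a real vector $y_z$ to each $z$. Measure with the effects $\varrho^{-1/2}\pi_{z'}\phi_{z'}\varrho^{-1/2}$. The outcome $z'$ has distribution $\pi$, and for every Hermitian family $U$,

$$\mathbb E|y_z-y_{z'}|^2\le2\sum_z\pi_z\operatorname{Tr}\phi_z|U-y_z|^2.\tag{4}$$

It suffices to check one coordinate. With $\varrho'=\sum_z\pi_zy_z\phi_z$, completing a square gives

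$$\mathbb E\,y_zy_{z'}=\|\varrho^{-1/4}\varrho'\varrho^{-1/4}\|_2^2\ge2\operatorname{Tr}\varrho'U-\|\varrho^{1/4}U\varrho^{1/4}\|_2^2\ge2\operatorname{Tr}\varrho'U-\operatorname{Tr}\varrho U^2,$$

which is (4).

*Step 3.* Put $\eta=\langle|Y|^2\rangle$ and $h=\lfloor K/6\rfloor$. Split $6h$ of the copies of $R$ into six groups of size $h$, and let $\bar Y^j$ be the average of $Y$ over group $j$. By symmetry, $\langle|\bar Y^i-\bar Y^j|^2\rangle\le4\eta/h$.

Apply (3) to the three pairs of groups, with $U=(\bar Y^1+\bar Y^2)/2$, and let $y_z=\operatorname{Tr}\phi_zU$. Then $\mathbb E|y_z|^2\le\eta$, and both $\bar Y^1$ and $\bar Y^2$ have mean square distance $O(\eta/h)$ from $y_z$. By (4) and the triangle inequality, a measurement of group 2 alone yields a vector $y=y_{z'}$ with

$$\mathbb E|y|^2\le\eta,\qquad\langle|\bar Y^1-y|^2\rangle=O(\eta/h).$$

These two bounds involve only the state of groups 1 and 2, so they also hold with $A$ present.

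For a Hermitian family $U$ acting outside $A$, define $\mathcal B(U)=\sum_{ab}\langle x_bx_a\otimes U_aU_b\rangle$. This is the quadratic form of $\Gamma$ on $\sum_a|a\rangle\otimes U_a\psi$, where $\psi$ purifies the state. Hence $|\mathcal B(U)|\le\Lambda\langle|U|^2\rangle$. Moreover,

$$\langle(x\cdot U)^2\rangle-\mathcal B(U)=\sum_{ab}\langle x_bx_a\otimes[U_b,U_a]\rangle.$$

Take $U=\bar Y^1-y$. Only operators on the same copy of $R$ fail to commute, so

$$\langle(x\cdot U)^2\rangle=\mathcal B(U)+\frac{\langle H^2\rangle-\mathcal B(Y)}h=O\Big(\frac{\Lambda\eta+\langle H^2\rangle}{K}\Big).$$

Finally, $\langle H\rangle=\langle x\cdot U\rangle+\langle x\cdot y\rangle$ and $|\langle x\cdot y\rangle|\le\kappa\sqrt\eta$. ∎

A channel $\mathcal N$ has *size* $(\kappa,\Lambda)$ if $2\mathcal N^*-\tau(\cdot)I$ is completely positive and $\mathcal N^*=\tau(\cdot)I+X_0+X_1$, where $X_0$ and $X_1$ have size $(\kappa,\Lambda)$. For a two-block channel the first condition is (1), and we always take $X_0$ and $X_1$ from the diagonal and off-diagonal blocks respectively. Dilution changes the size to $(\kappa/\sqrt K,\Lambda/K)$.

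**Lemma 2.** *Let $\Phi:A\to B$ be a two-block channel of size $(\kappa,\Lambda)$ and output dimension $d$. Then $\Delta(B|R)=O(\lambda\log(d/\lambda))$ in each of the following cases, provided $0<\lambda\le1$.*

*(a) The state on $AR$ is $K$-extendible with $K\ge6$, and $\lambda=\kappa^2+(1+\Lambda)/K$.*

*(b) The system $R$ consists of outputs of any number of channels whose second size parameter is at most $\Lambda\le1/48$, and $\lambda=\kappa^2+\Lambda^2$. The joint input is arbitrary.*

*Proof.* Let $\omega$ be the state on $BR$, and let $\sigma=\tau\otimes\omega_R$. We first show that it suffices to find a state $\xi$ with

$$[\operatorname{Tr}(\omega-\xi)Z]^2+[\operatorname{Tr}(\sigma-\xi)Z]^2=O(\lambda)\operatorname{Tr}\xi Z^2\tag{5}$$

for all Hermitian $Z$.

For any projective measurement, (5) bounds the chi-square divergences of the outcome distributions of $\omega$ and $\sigma$ from that of $\xi$. The squared Hellinger distance between the first two distributions is therefore $O(\lambda)$. Fidelity is attained by such a measurement [15]. With Hölder's inequality this gives

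$$\operatorname{Tr}\sqrt\omega\sqrt\sigma\ge\|\sqrt\omega\sqrt\sigma\|_1^2\ge1-O(\lambda).$$

From the spectral decompositions of $\omega$ and $\sigma$, form the distributions $\mathsf P_{ij}=\omega_i|\langle\omega_i|\sigma_j\rangle|^2$ and $\mathsf Q_{ij}=\sigma_j|\langle\omega_i|\sigma_j\rangle|^2$ [16]. They satisfy $D(\mathsf P\|\mathsf Q)=D(\omega\|\sigma)$ and $\sum(\sqrt{\mathsf P}-\sqrt{\mathsf Q})^2=O(\lambda)$. Since $\omega\le d^2\sigma$, we also have $\sum\mathsf P^2/\mathsf Q=\operatorname{Tr}\omega^2\sigma^{-1}\le d^2$.

Put $T=d^2/\lambda$. The function $r\ln r-r+1$ is $O(\ln T)(\sqrt r-1)^2$ for $r\le T$, and at most $r^2(\ln T)/T$ for $r>T$. Averaging it over $\mathsf Q$ with $r=\mathsf P/\mathsf Q$ gives the claimed bound on $\Delta(B|R)$.

To prove (5), write $Z=\sum_aP_a\otimes Y_a$ and $H_j=(X_j\otimes\mathrm{id})(Z)$. Then $\langle|Y|^2\rangle=\operatorname{Tr}\sigma Z^2$ and $\operatorname{Tr}(\omega-\sigma)Z=\langle H_0+H_1\rangle$.

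(a) Let $\omega'=\sum_b\Pi_b\omega\Pi_b$ and $\xi=(\omega'+\sigma)/2$, so that $\operatorname{Tr}(\xi-\sigma)Z=\langle H_0\rangle/2$. The block-diagonal and off-diagonal parts $Z_0,Z_1$ of $Z$ satisfy $\operatorname{Tr}\omega(Z_0^2+Z_1^2)=\operatorname{Tr}\omega'Z^2$. Also $H_0=\Phi^*(Z_0)-Y_0$ and $H_1=\Phi^*(Z_1)$. The Kadison–Schwarz inequality gives $\langle H_j^2\rangle\le4\operatorname{Tr}\xi Z^2$, and Lemma 1 gives (5).

(b) We replace $R$ by an extendible system without increasing second moments. This adapts the signed lifts of Zhu and Wang [17], with the order of products reversed. Let $K=\lfloor1/(8\Lambda)\rfloor$. For each channel $\mathcal M$ feeding $R$, with $\mathcal M^*=\tau(\cdot)I+X_0'+X_1'$, define

$$\mathcal E(\rho)=\frac\rho{2K}\oplus\frac\rho{2K}\oplus\Big(1-\frac1K\Big),\qquad\mathcal L(Y)=\tau(Y)I+2K\big(X_0'(Y)\oplus X_1'(Y)\oplus0\big).$$

Then $\mathcal E^*\mathcal L=\mathcal M^*$. As with dilution, products of the channels $\mathcal E$ give $K$-extendible states. Consider the Hermitian block matrices

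$$G_{ab}=\mathcal M^*(P_aP_b),\qquad\hat G_{ab}=\mathcal E^*\big(\mathcal L(P_b)\mathcal L(P_a)\big).$$

They agree in row and column $0$, where the entries are $I$ and $m_a=\mathcal M^*(P_a)$. On the indices $a,b\ge1$ we have $\|\hat G\|\le4K\Lambda\le1/2$. On the same indices, Kadison–Schwarz for $2\mathcal M^*-\tau(\cdot)I$ gives $G\ge I/2+2[m_am_b]$. Therefore $G-\hat G\ge0$ and $G+\hat G\ge2[m_am_b]_{a,b\ge0}\ge0$.

The relation $-G\le\hat G\le G$ is preserved by tensor products. Indeed, it says that $\hat G=G^{1/2}JG^{1/2}$ for a Hermitian contraction $J$.

Replace every $\mathcal M$ by its $\mathcal E$, and apply $\bigotimes\mathcal L$ to each $Y_a$ to get $\hat Y_a$ and $\hat H_j$. Then $\langle\hat H_j\rangle=\langle H_j\rangle$. Evaluate the inequalities

$$\textstyle\bigotimes\hat G\le\bigotimes G,\qquad\Gamma\otimes\bigotimes\hat G\le\Lambda I\otimes\bigotimes G$$

on the real coefficients of the $Y_a$ in the product basis. They give $\langle|\hat Y|^2\rangle\le\langle|Y|^2\rangle$ and $\langle\hat H_j^2\rangle\le\Lambda\langle|Y|^2\rangle$. Lemma 1 now gives (5) with $\xi=\sigma$. ∎

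***Pairs of channels at separated scales.—*** We pair a channel controlled by Lemma 2(a) with one controlled by Lemma 2(b). Combining two different reasons for low capacity goes back to Smith and Yard [18]. Tensor products of free families were used for additivity questions in Ref. [7].

**Lemma 3.** *There is $c_0>0$ such that, for every large power of two $q$, there are channels $\mathcal W_q,\mathcal V_q$ with outputs made of qubits and with the following properties.*

*(i) $f(\mathcal W_q\otimes\mathcal V_q)\ge4c_0q^{-7}$.*

*(ii) Let $B$ be the output of one use of either channel. Let $R$ consist of outputs of other uses of that same channel, and of any uses of $\mathcal W_{q'},\mathcal V_{q'}$ with $q'\ge q^6$. Then $\Delta(B|R)\le c_0q^{-7}$ for every joint input.*

*Proof.* Set $u=q^4$ and $k=q^{10}$. For $i\le k$, let $a_i:\mathbb C^{uD}\to\mathbb C^D$ be $k^{-1/2}$ times a row of $u$ Gaussian matrices, all independent and normalized as in the Preliminaries. Define $b_i$ in the same way with dimension $D'$. Let $W$ be the two-block channel of $(a,b)$, and let $V$ be that of $(a^T/\sqrt u,b^T/\sqrt u)$. We will choose the matrices so that these channels have

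$$\kappa^2=O\big((1+v)^2/k\big),\qquad\Lambda=O(v),\tag{6}$$

with $v=u$ for $W$ and $v=1/u$ for $V$. Complex conjugation does not change the size, so for $V$ we may use adjoints in place of transposes.

*The limiting operators.* In the Fock space limit, $a_i=(S_i+\sqrt u\,T_i^\dagger)/\sqrt k$, where

$$S_i=\sum_s\langle s|\otimes e_{is},\qquad T_i=u^{-1/2}\sum_s|s\rangle\otimes e'_{is},\qquad S_i^\dagger S_j=\delta_{ij}I,\quad T_i^\dagger T_j=\delta_{ij}I.$$

The family $a_i^\dagger/\sqrt u$ has the same form, with $S,T$ exchanged and $u$ replaced by $1/u$. It is therefore enough to treat $\alpha_i=(S_i+\sqrt v\,T_i^\dagger)/\sqrt k$ with $1/k\le v\le k$. Put

$$g_{ij}=k\alpha_i^\dagger\alpha_j-\delta_{ij}I=\sqrt v\,(T_iS_j+S_i^\dagger T_j^\dagger)+vT_iT_j^\dagger.$$

Orthogonality of the ranges gives

$$\Big\|\sum_i\alpha_i^\dagger\alpha_i\Big\|\le4,\quad\Big\|\sum_iy_i\alpha_i\Big\|\le\frac{1+\sqrt v}{\sqrt k}\|y\|_2,\quad\Big\|\sum_{ij}y_{ij}g_{ij}\Big\|\le(2\sqrt v+v)\|y\|_2.\tag{7}$$

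Next consider a block matrix whose entries are a word in these isometries, with each index occurring once. It factors into one row or column of operators for each letter. An isometry with a row index, or an adjoint with a column index, contributes norm $\sqrt k$. Any other letter contributes norm 1, and so does a contracted pair $\delta_{ij}$ joining a row index to a column index. Expanding the products and contracting where possible gives

$$\Big\|\sum_{il}|i\rangle\langle l|\otimes\alpha_l^\dagger\alpha_i\Big\|,\ \Big\|\sum_{il}|i\rangle\langle l|\otimes\alpha_l\alpha_i^\dagger\Big\|\le\frac{1+2\sqrt{vk}+v}k\le4\sqrt{\frac vk},\tag{8}$$

$$\Big\|\sum_{ijlm}|ij\rangle\langle lm|\otimes g_{lm}g_{ji}\Big\|\le2vk+2v+4v^{3/2}\sqrt k+v^2\le9vk.\tag{9}$$

*Finite matrices.* By strong convergence, choose $b$ so that (7)–(9) hold within a factor $5/4$ for both values of $v$. A finite net makes the bounds uniform in $y$. For the resulting matrices $\beta$ and the limiting $\alpha$, orthogonality of the ranges gives

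$$\Big\|\sum_{ij}y_{ij}\alpha_i^\dagger\otimes\beta_j\Big\|\le\frac{1+\sqrt v}{\sqrt k}\Big(\sum_i\Big\|\sum_jy_{ij}\beta_j\Big\|^2\Big)^{1/2}=O\Big(\frac{1+v}k\Big)\|y\|_2.\tag{10}$$

With $b$ fixed, choose $a$ so that (7)–(10) hold within a factor $5/4$. By the law of large numbers we may also require $\sum_i\operatorname{Tr}a_i^\dagger a_i\ge uD/2$ and $\sum_i\operatorname{Tr}b_i^\dagger b_i\ge uD'/2$.

Now use the basis of matrix units multiplied by $\sqrt{2k}$. On a diagonal block, $X_0$ is the orthogonal projection onto traceless matrices followed by $|i\rangle\langle j|\mapsto g_{ij}/(20k)$. The projection cannot increase the size, and the two blocks act on orthogonal input summands. Thus (7) and (9) give (6) for $X_0$.

On the off-diagonal blocks, $X_1(|1i\rangle\langle2j|)=\alpha_i^\dagger\otimes\beta_j/20$, so (10) bounds $\kappa$. The product of two such operators vanishes. Hence $\Gamma$ is a direct sum of two terms, each $k/200$ times a tensor product of two matrices of the form (8). This gives (6) for $X_1$.

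*The joint gain.* The input spaces of $W$ and $V$ agree after exchanging summands, and have dimension $2uDD'$. Under this identification,

$$V^*(|2j\rangle\langle1i|)=u^{-1}\,\overline{W^*(|1i\rangle\langle2j|)}.$$

Send a maximally entangled state through $W\otimes V$. The traceless contraction $\sum_{ij}|1i\rangle\langle2j|\otimes|2j\rangle\langle1i|+\text{h.c.}$ then has expectation

$$\frac2{400u}\cdot\frac{\sum_i\operatorname{Tr}a_i^\dagger a_i\ \sum_j\operatorname{Tr}b_j^\dagger b_j}{2uDD'}\ge\frac1{1600}.$$

By Pinsker's inequality, the output deficit is at least an absolute constant $4c_0$.

Set $\mathcal W_q=W_{[q^6]}$ and $\mathcal V_q=V_{[q]}$. Both labels equal 1 with probability $q^{-7}$, which proves (i).

For $\mathcal W_q$ in (ii), the memory is $q^6$-extendible. Lemma 2(a) applies to $W$ with $\lambda=O(q^{-2})$, and dilution gives $\Delta(B|R)=O(q^{-8}\log q)$.

For $\mathcal V_q$, note that $\mathcal W_{q'}$ has $\Lambda=O(q'^{-2})$ and $\mathcal V_{q'}$ has $\Lambda=O(q'^{-5})$. Thus $V$ and all the memory channels have $\Lambda=O(q^{-4})$. Lemma 2(b) applies with $\lambda=O(q^{-8})$, and dilution gives $\Delta(B|R)=O(q^{-9}\log q)$. Both bounds are below $c_0q^{-7}$ for large $q$. ∎

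***A gain that needs every channel.—*** Given channels $\mathcal M_1,\dots,\mathcal M_L$, say that a vector $p\in\mathbb R^L$ *covers* a set $J$ if $f(\mathcal M^{\mathbf n})\le p\cdot\mathbf n$ for all $\mathbf n$ supported in $J$.

**Lemma 4.** *For every $L\ge2$ there are channels $\mathcal M_1,\dots,\mathcal M_L$, with outputs made of qubits, and a vector $p^0$ that covers every proper subset of $\{1,\dots,L\}$ but not the whole set.*

*Proof.* For $i<L$, take the pairs $\mathcal W_i,\mathcal V_i$ of Lemma 3 at scales $q_i$ with $q_{i+1}=q_i^6$. Let $p_i^0=c_0q_i^{-7}$, and let $d_i$ be the output dimension of $\mathcal W_i$. Choose positive integers $m_i$ successively so that $m_ip_i^0\ge2\sum_{j<i}m_j\log d_j$. Set

$$\mathcal M_i=\mathcal V_i\quad(i<L),\qquad\mathcal M_L=\bigotimes_{i<L}\mathcal W_i^{\otimes m_i}.$$

In the chain rule, order the uses of the $\mathcal V_i$ by decreasing $i$. Lemma 3(ii) then shows that $\{1,\dots,L-1\}$ is covered. Consequently the numbers

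$$\gamma_i=\sup_{\mathbf n:\,n_L\ge1}\frac1{n_L}\Big[f\Big(\bigotimes_{i<j<L}\mathcal W_j^{\otimes m_jn_L}\otimes\mathcal V_j^{\otimes n_j}\Big)-\sum_{i<j<L}p_j^0n_j\Big]$$

are finite, since each use of $\mathcal W_j$ adds at most $2\log d_j$. Superadditivity and Lemma 3(i), with $n_i=m_in_L$, give $\gamma_{i-1}\ge\gamma_i+3m_ip_i^0$. Hence $\gamma_0\ge\gamma_i+3m_ip_i^0$ for $1\le i<L$.

Suppose that $n_i=0$ for some $i<L$ and that $n_L\ge1$. Apply the chain rule to $\mathcal M^{\mathbf n}$ and its tensor powers in this order:

1. all uses of $\mathcal W_j$ and $\mathcal V_j$ with $j>i$;
2. the uses of $\mathcal W_i$;
3. the uses of $\mathcal V_{i-1},\dots,\mathcal V_1$;
4. the uses of $\mathcal W_j$ with $j<i$.

The first group is bounded by the definition of $\gamma_i$, the next two by Lemma 3(ii), and the last by dimension. Thus

$$f(\mathcal M^{\mathbf n})-\sum_{j<L}p_j^0n_j\le n_L(\gamma_i+2m_ip_i^0)\le n_L(\gamma_0-m_ip_i^0).$$

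Put $p_L^0=\gamma_0-\min_im_ip_i^0$. Then $p^0$ covers every proper subset. It does not cover the whole set, because $p_L^0<\gamma_0$. ∎

***Subtracting capacity.—*** Scrambling at rate $p$ removes $p$ bits for each use of the underlying channel, even when inputs are entangled across blocks.

**Lemma 5.** *Let $p\ge0$ and $\mathcal T_j=\mathcal M_j^{(t,p_j)}$. The following hold as $t\to\infty$.*

*(i) For fixed $\mathbf b$, $\ \chi(\mathcal T^{\mathbf b})\ge t[f(\mathcal M^{\mathbf b})-p\cdot\mathbf b]-o(t)$.*

*(ii) If $p'$ covers $J$, then uniformly in $\mathbf n$ supported in $J$,*

$$f(\mathcal T^{\mathbf n})\le t\sum_jn_j\max(p_j'-p_j,0)+o(t)|\mathbf n|.$$

*(iii) If also $p_j'<p_j$ for all $j$, then for these $\mathbf n$ we have $f(\mathcal T^{\mathbf n})\le2^{-ct}|\mathbf n|$, with $c>0$ independent of $t$ and $\mathbf n$.*

*Proof.* For (i), use an input of maximal deficit and choose the sender's Pauli operators uniformly. The average output is maximally mixed. Mixing $M$ unitaries raises the entropy of each signal by at most $\log M$.

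For (ii) and (iii), define $f_\alpha$ like $f$, but from the Rényi deficit $(\alpha-1)^{-1}\log(d^{\alpha-1}\operatorname{Tr}\omega^\alpha)$, where $d$ is the dimension of $\omega$. We first show that $f_\alpha(\mathcal N)\to f(\mathcal N)$ as $\alpha\downarrow1$, for any $\mathcal N$ with output made of qubits.

Let the sender apply a Pauli operator of her choice to the output of $\mathcal N$. The enlarged channel has capacity at most $f(\mathcal N)$. Fix $r>f(\mathcal N)$ and an output $\omega$ of $\mathcal N^{\otimes t}$, of dimension $d^t$. Let $\Pi$ project onto its eigenvalues above $2^{tr}/d^t$, so that $\tau(\Pi)\le2^{-tr}$.

Encode $\lceil2^{tr}\rceil$ messages by independent random Pauli operators $U_z$. Decode with the effects $\Sigma^{-1/2}\Pi_z\Sigma^{-1/2}$, where $\Pi_z=U_z\Pi U_z^\dagger$ and $\Sigma=\sum_z\Pi_z$. A unit vector $v$ in the range of $\Pi_z$ is decoded correctly with probability at least

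$$\langle v|\Sigma^{-1/2}|v\rangle^2\ge1/\langle v|\Sigma|v\rangle.$$

The mean of $\langle v|\Sigma|v\rangle$ over the other codewords is at most 2. Some code therefore succeeds with probability at least $\frac12\operatorname{Tr}\omega\Pi$, and the strong converse gives $\operatorname{Tr}\omega\Pi\le2e^{-ct}$. Hence

$$d^{t(\alpha-1)}\operatorname{Tr}\omega^\alpha\le2^{tr(\alpha-1)}+2e^{-ct}d^{t(\alpha-1)}.$$

Thus $f_\alpha(\mathcal N)\le r$ once $d^{\alpha-1}\le e^c$.

It follows that for each $\zeta>0$ there is $\alpha\in(1,2]$ with

$$f_\alpha(\mathcal M^{\mathbf n})\le p'\cdot\mathbf n+\zeta|\mathbf n|\quad\text{for all }\mathbf n\text{ supported in }J.\tag{11}$$

Indeed, fix a large integer $Q$ and round $\mathbf n\ne0$ to $n_j'=\lceil Qn_j/|\mathbf n|\rceil$. Only finitely many vectors $\mathbf n'$ arise, so one $\alpha$ gives $f_\alpha(\mathcal M^{\mathbf n'})\le p'\cdot\mathbf n'+1$ for all of them. Then use $Qf_\alpha(\mathcal M^{\mathbf n})\le|\mathbf n|f_\alpha(\mathcal M^{\mathbf n'})$.

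We now use the interpolation and mean-zero expansion familiar from multipartite covering and decoupling [19]. Let $\|Y\|_\alpha=(\mathbb E\,\tau(|Y|^\alpha))^{1/\alpha}$, where the mean is over the seeds, and put $s=1-1/\alpha$. Write the scrambling map of one block as $\mathcal D+\mathcal R$, where $\mathcal D(Y)=\tau(Y)I$.

The map $\mathcal R\otimes\mathrm{id}$ has norm at most 2 for $\alpha=1$. By pairwise independence, it has norm at most $M^{-1/2}$ for $\alpha=2$. Riesz–Thorin interpolation gives norm at most $2M^{-s}$ in between.

Consider any number of uses of the $\mathcal T_j$ with $j\in J$. By convexity we may fix the sender's Pauli labels. Let $Y$ be the state before scrambling, multiplied by its dimension, and expand $\bigotimes(\mathcal D+\mathcal R)(Y)$. In each term, $\mathcal D$ removes some blocks and (11) bounds the marginal on the others. The triangle inequality gives

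$$\Big\|\bigotimes(\mathcal D+\mathcal R)(Y)\Big\|_\alpha\le\prod_{\text{blocks}}\Big(1+2^{1+st(p_j'+\zeta-p_j)}\Big),$$

where $j$ is the type of the block. The output deficit is at most $s^{-1}$ times the logarithm of the left side. Therefore

$$f(\mathcal T^{\mathbf n})\le\frac1s\sum_jn_j\log\Big(1+2^{1+st(p_j'+\zeta-p_j)}\Big).$$

Since $\zeta$ is arbitrary, (ii) follows. Taking $\zeta<\min_j(p_j-p_j')$ gives (iii). ∎

***Realizing every capacity function.—*** Take the channels and the vector $p^0\ge0$ of Lemma 4. Let $\mathcal P$ be the set of vectors that cover the whole set. It is nonempty, closed, convex and upward closed, and $p^0\notin\mathcal P$. Let $\Omega$ be the open set of vectors that exceed $p^0$ in every coordinate.

*Proof of Theorem 2.* List the sets outside $\mathcal F$ as $J_1,\dots,J_L$, repeating one if needed so that $L\ge2$. Choose $p\in\Omega\setminus\mathcal P$, and choose $\mathbf b$ with $f(\mathcal M^{\mathbf b})>p\cdot\mathbf b$. As in replicated secret sharing [20], set

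$$\mathcal N_i=\bigotimes_{j:\,i\notin J_j}\mathcal T_j^{\otimes b_j}.$$

The channels in $J_j$ contain no copy of $\mathcal T_j$, so Lemma 5(iii) applies with $p'=p^0$. A set in $\mathcal F$ lies inside no $J_j$. Its channels therefore contain all of $\mathcal T^{\mathbf b}$, and Lemma 5(i) applies. ∎

*Proof of Theorem 1.* We first treat $F=c\min(n_1,\dots,n_L)$, with $c>0$ and $L\ge2$. The idea is to scramble at rates just below a smooth boundary point of $\mathcal P$, near which $\mathcal P$ resembles a half-space.

The set $\Omega$ meets both $\mathcal P$ and its complement, so it meets the boundary of $\mathcal P$. Boundary points with a unique supporting hyperplane are dense in the boundary of a closed convex set with nonempty interior. Choose such a point $p^*\in\Omega$, and let $w\ge0$ be its inward normal, scaled so that $\sum_jw_j=1$.

For each $\zeta>0$ we have $p^*-\zeta\mathbf 1\notin\mathcal P$. Hence some nonzero integer vector $\mathbf b$ satisfies

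$$f(\mathcal M^{\mathbf b})>p^*\cdot\mathbf b-\zeta|\mathbf b|.\tag{12}$$

As $\zeta\to0$, every limit point of $\mathbf b/|\mathbf b|$ is an inward normal at $p^*$. Thus $\mathbf b/|\mathbf b|\to w$.

All $w_j$ are positive. If $w_j=0$, deleting the uses of $\mathcal M_j$ would change $f$ by $o(|\mathbf b|)$. Then $f(\mathcal M^{\mathbf b})\le p^0\cdot\mathbf b+o(|\mathbf b|)$, contradicting (12).

Fix $\eta\in(0,1)$ and set $p=p^*-\delta\mathbf 1$. Let $p^{(j)}$ be $p$ with its $j$th coordinate raised by $\delta(1+\eta)/w_j$. The direction $(p^{(j)}-p^*)/\delta$ has inner product $\eta>0$ with $w$. Since the supporting hyperplane is unique, a small $\delta>0$ gives $p^{(j)}\in\mathcal P$ for every $j$, as well as $p\in\Omega$.

Now choose $\mathbf b$ satisfying (12) with $\zeta\le\eta\delta$ and with $b_j\le(1+\eta)w_j|\mathbf b|$ for all $j$. Put $\mathcal A_j=\mathcal T_j^{\otimes b_j}$ and $\mu=t\delta|\mathbf b|$. Lemma 5 gives

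$$\chi\Big(\bigotimes_j\mathcal A_j\Big)\ge(1-\eta)\mu-o(t),\qquad f(\mathcal A^{\mathbf n})\le(1+\eta)^2\mu\min_jn_j+o(t)|\mathbf n|.$$

It also gives $f(\mathcal A^{\mathbf n})=o(1)|\mathbf n|$ whenever $n_1=0$.

To fix the scale, replace $\mathcal A_1$ by its dilution with $K=\lceil\mu/c\rceil$ labels, and call the resulting family $\mathcal B$. The Holevo information of the product falls by at most a factor $K$. For an upper bound, place the diluted uses last in the chain rule. Dilution is a processing of the output, so

$$f(\mathcal B^{\mathbf n})\le f(\mathcal A^{(0,n_2,\dots,n_L)})+f(\mathcal A^{\mathbf n})/K.$$

Consequently, uniformly in $\mathbf n$,

$$\big(c(1-\eta)-o(1)\big)\min_jn_j\le C(\mathcal B^{\mathbf n})\le c(1+\eta)^2\min_jn_j+o(1)|\mathbf n|.$$

Taking $\eta$ small and $t$ large proves this case.

A general $F$ is the infimum of its linear majorants, and their coefficients are nonnegative. By compactness of the simplex, $F$ is within $\varepsilon|\mathbf n|/2$ of $c\min_{j\le L}\sum_iz_{ji}n_i$, for some $c>0$, some $L\ge2$ and nonnegative integers $z_{ji}$. The same representation appears in the theory of totally balanced games [21]. Take $\mathcal N_i=\bigotimes_j\mathcal B_j^{\otimes z_{ji}}$, with the $\mathcal B_j$ accurate enough that the remaining error is at most $\varepsilon|\mathbf n|/2$.

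For the converse, $C(\mathcal N^{\mathbf n})$ is homogeneous and superadditive. It is also Lipschitz, since an extra output of dimension $d$ adds at most $2\log d$. It therefore extends to a continuous, concave and homogeneous function. ∎

***Lossy compression over classical channels.—*** If $\mathcal N$ is classical, or more generally entanglement breaking, then $C(\mathcal N\otimes\mathcal S)=C(\mathcal N)+C(\mathcal S)$ for every channel $\mathcal S$ [22]. Such channels realize only linear functions $F$. By (2), exchanging one of them for another of lower capacity never raises $\Theta_N$, even when the companion is quantum.

Block coding matters in this comparison, because single-use reversals also occur classically. A binary symmetric channel with error probability $1/5$ has capacity about $0.28$ and pays $8/15$ in one round of the three-box game. A binary erasure channel with erasure probability $1/2$ has capacity $1/2$ and pays only $1/2$. The reversal in Table I has no such classical counterpart.

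***Discussion.—*** Sending independent codes over separate groups of channels makes the capacity concave in the numbers of channel uses. Theorem 1 shows that, up to approximation and without a bound on dimension, there is no further constraint. This proves a strong form of the context dependence proposed in Ref. [1]: no number assigned to a single channel can rank its utility for lossy transmission in every combination.

The result has two limits. Some approximation is unavoidable, since a channel of exactly zero capacity has a constant output and cannot help another channel. Also, our construction gives no effective bound on the dimensions, because we use strong convergence and the strong converse only qualitatively. Qubit-to-qubit channels cannot show the effect, as they are strongly additive [23]. The smallest dimensions that allow a reversal under block coding remain open.
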